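# On the GL(N) eigenvariety: asymmetric slopes and the non-existence of classical families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spin refinements of symplectic cusp forms on GL(2n) vary $p$-adically over the whole pure weight space. Such variation is expected to be impossible without some form of self-duality. We prove an unconditional result in this direction in every rank. For $p\ge5$, consider a point of the GL(N) eigenvariety at which $U_{p,i}$ has positive slope, while $U_{p,i-1}$, $U_{p,i+1}$ and $U_{p,N-i}$ have slope zero. We show that it lies on no classical family of full dimension, self-dual or not. This follows from a finiteness theorem for cusp forms with such slopes. There is no hypothesis on the tame level or on residual Galois representations.

## 1. Introduction

### 1.1. Motivation

A regular algebraic cuspidal automorphic representation (RACAR) of $\mathrm{GL}_N(\mathbf A)$ has pure weight. A $p$-adic family of RACARs therefore lives over the pure weight space $\mathscr W_0$, which has dimension $\lfloor N/2\rfloor+1$.

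For $N=2n$, Barrera Salazar, Dimitrov, Graham, Jorza and Williams [BDGJW] construct families of this dimension through spin refinements of symplectic RACARs, together with $p$-adic $L$-functions over them. A RACAR with regular Satake parameter has $(2n)!$ refinements, and only $2^nn!$ of those of a symplectic RACAR are spin. Can the others also be placed in families over $\mathscr W_0$?

The expected answer is no, unless some self-duality is present. This was conjectured by Ash–Pollack–Stevens for $\mathrm{GL}_3$ [APS08] and by Calegari–Mazur for Bianchi forms [CM09]. Higher rank is discussed in [BGW, §1]. The difficulty is that nothing is assumed about the other members of a hypothetical family, so neither functoriality nor period integrals can be applied to them.

On a self-dual refinement, $U_{p,i}$ and $U_{p,N-i}$ have the same normalised slope. We show that part of this symmetry is forced on every classical family over $\mathscr W_0$.

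### 1.2. Set-up and previous work

Let $p\ge5$ and $N\ge3$. Fix a level $K=K^p\,\mathrm{Iw}$, where $\mathrm{Iw}$ is the Iwahori subgroup at $p$. For $0\le r\le N$ put
$$\omega_r=(1,\dots,1,0,\dots,0),\qquad t_r=\mathrm{diag}(p,\dots,p,1,\dots,1),$$
with $r$ entries of the first kind. In weight $\lambda$ we write $U_r=\lambda(t_r)[\mathrm{Iw}\,t_r\,\mathrm{Iw}]$ for the integrally normalised Hecke operator, and $\alpha_r$ for an eigenvalue of it.

Fix $1\le i\le N-1$ with $i\ne N/2$, and put
$$J=\{i-1,\ i+1,\ N-i\}\cap\{1,\dots,N-1\},\qquad \eta=\omega_i+\omega_{N-i}.$$
The weight $\eta$ is pure. We study eigensystems satisfying
$$v_p(\alpha_i)>0,\qquad v_p(\alpha_r)=0\ \text{ for all } r\in J. \tag{$\dagger_i$}$$
The remaining slopes are unrestricted.

The closest earlier results are the following.

- Self-dual refinements vary over $\mathscr W_0$ under non-criticality hypotheses, by [Xia18] and [BDGJW].
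- A symplectic family through a non-spin refinement has dimension less than $n+1$, by [BGW, Thm. A]. This leaves open families whose members are not symplectic.
- Particular ordinary eigenclasses are shown to be rigid, with the help of machine computation, in [APS08] for $\mathrm{GL}_3$ and in [CM09, Ser22] for Bianchi forms.

### 1.3. New input

Taking the ordinary part for the operators $U_r$ with $r\in J$ leaves an action of $\mathrm{GL}_2(\mathbf Q_p)$, placed in rows $i$ and $i+1$. We use it to obtain two incompatible estimates for the degree of a family satisfying $(\dagger_i)$.

**An upper bound.** Lowering the weight of this $\mathrm{GL}_2$, while keeping the central character of the Levi subgroup, destroys purity and so kills interior cohomology. We show that it changes the dimension of the ordinary part by a bounded amount. For this we make Fu's estimates for Iwasawa modules [Fu24] uniform in an extra variable. A family in the direction $\eta$ must then have finite degree.

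**A lower bound.** A non-ordinary component of the eigencurve of a definite quaternion algebra has infinite degree, by Liu–Wan–Xiao [LWX17], Diao–Liu [DL16] and Hattori–Newton [HN20]. We prove a local version of this theorem for $\Lambda$-adic representations of $\mathrm{GL}_2(\mathbf Q_p)$. To apply it, we represent the ordinary cohomology of $\mathrm{GL}_N$ by a complex of projective Iwasawa modules with a strict action of $\mathrm{GL}_2(\mathbf Q_p)$. This extends to complexes a device of Paškūnas [Paš04, BP12].

### 1.4. Main results

Write $H_!(K,\lambda)^{\mathrm{ord}}$ for the part of the total interior cohomology on which every $U_r$ with $r\in J$ has slope zero.

**Theorem A.** *Let $\lambda$ be a pure dominant weight.*

1. *The dimension of $H_!(K,\lambda+k\eta)^{\mathrm{ord}}$ is bounded independently of $k\ge0$.*
2. *For every $h>0$ and all sufficiently large $k$, no eigenvalue of $U_i$ on this space has valuation in $(0,h]$.*

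*In particular, only finitely many refined RACARs of level $K$ and weight in $\lambda+\mathbf Z_{\ge0}\,\eta$ satisfy $(\dagger_i)$ with $v_p(\alpha_i)\le h$.*

Hida theory gives (1) if $U_i$ is also required to be ordinary. Here there is no condition on $U_i$.

Let $\mathscr E$ be Hansen's eigenvariety for $\mathrm{GL}_N$ of tame level $K^p$, over the full weight space [Han17]. A *full classical family* through $x\in\mathscr E$ is a closed analytic subset $\mathscr C\ni x$ of a neighbourhood of $x$ such that:

- $\mathscr C$ has pure dimension $\dim\mathscr W_0$;
- refined RACARs of level $K$ are Zariski-dense in a basis of neighbourhoods of $x$ in $\mathscr C$.

The Shalika families of [BDGJW] are examples.

**Theorem B.** *Let $x\in\mathscr E$ satisfy $(\dagger_i)$.*

1. *No full classical family passes through $x$.*
2. *If $x$ comes from a strongly non-critical refined RACAR, then the cuspidal classical points are not Zariski-dense in any irreducible component of $\mathscr E$ through $x$.*

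Here *strongly non-critical* means that overconvergent and classical cohomology agree at $x$, both with and without compact supports.

### 1.5. Application: non-spin refinements

Let $\pi$ be a RACAR that is unramified and ordinary at $p$. Index its refinements $\tilde\pi_w$ by $w\in S_N$, with $\tilde\pi_1$ the ordinary one.

**Corollary C.** *Let $i\neq N/2$. Suppose that $w$ exchanges $i$ and $i+1$, and preserves $\{1,\dots,i-1\}$ and $\{1,\dots,N-i\}$. Then $\tilde\pi_w$ lies on no full classical family, of any tame level.*

For example, let $\pi=\mathrm{Sym}^{2n-1}\Delta$, which is automorphic by [NT21], and let $p=11$. Then $\tilde\pi_1$ varies over $\mathscr W_0$ by [BDGJW, Thm. A]. The $2n-2$ refinements obtained from it by a simple reflection other than $(n,\,n+1)$ do not, even if the other members of the family are allowed to be arbitrary RACARs.

### 1.6. Remarks on assumptions

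These results fall short of the full expectation in §1.1. They say nothing about ordinary families, or about families whose non-ordinary indices are symmetric under $r\mapsto N-r$. The condition at $N-i$ is the asymmetry we want to exclude. The conditions at $i\pm1$ belong to the method, since they isolate a copy of $\mathrm{GL}_2(\mathbf Q_p)$. The hypothesis $p\ge5$ allows us to quote [Paš13].

### 1.7. Structure of the paper

Part I expresses ordinary cohomology through representations of $\mathrm{GL}_2(\mathbf Q_p)$. Part II contains the local results, of which the main ones are Proposition 5.2 and Theorem 6.1. Part III proves Theorems A and B and Corollary C.

# Part I. Automorphic results

## 2. Set-up and notation

Let $E/\mathbf Q_p$ be a finite extension, which we enlarge when necessary, with ring of integers $\mathcal O$ and uniformiser $\varpi$. Write $x\in\mathbf Q_p^\times$ as $p^{v_p(x)}\tau(x)\langle x\rangle$, with $\tau(x)\in\mu_{p-1}$ and $\langle x\rangle\in\Gamma:=1+p\mathbf Z_p$.

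Put $\Lambda=\mathcal O[[\Gamma]]=\mathcal O[[T]]$, where $T=[\exp p]-1$. Let $\mathscr B$ be the associated open unit disc. For $k\in\mathbf Z$, let $w_k\in\mathscr B$ be the point $[x]\mapsto x^k$.

Let $Z_1\cong\Gamma$ be the corresponding group of scalar matrices, and put
$$\mathsf G=\mathrm{GL}_2(\mathbf Q_p)/p^{\mathbf Z}Z_1.$$
Let $\mathsf K\supset\mathsf I\supset\mathsf K_1$ be the images of $\mathrm{GL}_2(\mathbf Z_p)$, of its Iwahori subgroup and of its first congruence subgroup. Then $\mathsf K_1$ is also the first congruence subgroup of $\mathrm{SL}_2(\mathbf Z_p)$. Define
$$\mathcal S_{k,l}=\mathrm{Sym}^l(E^2)\otimes\langle\det\rangle^{-l/2},$$
with $\Lambda$ acting through $w_k$. This is a representation of $\mathrm{GL}_2(\mathbf Q_p)/Z_1$.

Shrinking $K^p$ only strengthens our theorems, so we take it neat. Let $S_K$ be the locally symmetric space, and $V_\lambda$ the algebraic representation of highest weight $\lambda$. For $?\in\{c,\varnothing,\partial\}$, let $H_?(K,\lambda)$ be the total compactly supported, usual or boundary cohomology of $S_K$ with coefficients in $V_\lambda^\vee(E)$. Let $H_!$ be the image of $H_c\to H$. We use three standard facts.

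- The eigensystem of a refined RACAR of level $K$ and weight $\lambda$ occurs in $H_!(K,\lambda)$, and does not occur in $H_\partial(K,\lambda)$.
- $H_!(K,\lambda)=0$ unless $\lambda$ is pure, that is, unless the gaps $\lambda_r-\lambda_{r+1}$ are invariant under $r\mapsto N-r$. Indeed, interior classes come from essentially unitary representations, so [BoW00, II.6.12] applies.
- By the long exact sequence,
$$2\dim H_!=\dim H_c+\dim H-\dim H_\partial. \tag{2.1}$$
The same holds on generalised eigenspaces of commuting Hecke operators.

## 3. Ordinary parts

Let $P=LN_P$ be the standard parabolic subgroup with breaks exactly at $J$. Then $L=\mathrm{GL}_2\times L'$, with $\mathrm{GL}_2$ in rows $i$ and $i+1$. From now on $\det$ is the determinant of this factor. The weight $\chi=\omega_{i-1}+\omega_{N-i}$ is a character of $L$, and $\eta=\chi+e_i$.

Fix $\lambda$ as in Theorem A. Subtracting a multiple of $\eta$, we may assume that its gaps at $i$ and $N-i$ are zero. Fix an integer $k_0$. Call $(k,l)$ *relevant* if
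$$0\le l\le k,\qquad k\equiv k_0 \pmod{p-1},\qquad l\equiv k\pmod{2(p-1)}.$$
For such a pair put
$$\lambda_{k,l}=\lambda+k\eta-\tfrac{k-l}{2}(e_i-e_{i+1}).$$
This weight is dominant. Its gap at $i$ is $l$, and its gap at $N-i$ is at least $k$. Hence
$$\lambda_{k,l}\text{ is pure if and only if } l=k. \tag{3.1}$$

Let $W=(V^L_\lambda)^\vee\otimes\tau(\chi\det)^{-k_0}$ and $\psi=\langle\chi\rangle^{-1}\langle\det\rangle^{-1/2}$. Comparing highest weights gives an isomorphism of $L(\mathbf Z_p)$-representations
$$(V^L_{\lambda_{k,l}})^\vee\cong\mathcal S_{k,l}\otimes\psi^k\otimes W. \tag{3.2}$$
The group $\mathrm{GL}_2(\mathbf Z_p)$ acts on $W$ through a character of $\det$. We extend this action to $\mathrm{GL}_2(\mathbf Q_p)$ by letting $\mathrm{diag}(p,1)$ act trivially. The action of $\mathrm{diag}(p,1)$ on the right of (3.2) is then its integrally normalised action on the left.

For $\mathsf H\in\{\mathsf I,\mathsf K_1\}$, let $K_{\mathsf H}\subset K$ be the subgroup whose $\mathrm{GL}_2$-block lies in $\mathsf H$ modulo $p$. Thus $K_{\mathsf I}=K$.

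**Proposition 3.1.** *For each $?$ there is a complex $\Pi_?$ of smooth representations of $(\mathrm{GL}_2(\mathbf Q_p)/Z_1)\times\Gamma$ on torsion $\mathcal O$-modules with the following properties.*

1. *Its Pontryagin dual is homotopy equivalent over $\Lambda[[\mathsf K]]$ to a bounded minimal complex $C_?$ of finitely generated projective modules.*
2. *For $(k,l)$ relevant, the total cohomology of $\mathrm{Hom}_{\Lambda[[\mathsf H]]}(C_?,\mathcal S_{k,l})$ is $H_?(K_{\mathsf H},\lambda_{k,l})^{\mathrm{ord}}$.*
3. *For $\mathsf H=\mathsf I$, the double coset of $\mathrm{diag}(p,1)$ acts as $U_iU_{i-1}^{-1}$. The automorphism $S$ of $\Pi_?$ given by the scalar matrix $p$ acts as $U_{i+1}U_{i-1}^{-1}$.*

*Proof.* This is Hida's independence of level and weight [Hid98], in the form given in [Eme10] and [CN23, §2.2]. We recall the construction.

Let $\mathcal I^\bullet$ be a bounded below complex of injective smooth $\mathrm{GL}_N(\mathbf Q_p)$-representations computing completed $?$-cohomology with coefficients in $E/\mathcal O$. Put $N_0=N_P(\mathbf Z_p)$ and $t_P=\prod_{r\in J}t_r$. The elements of $L(\mathbf Q_p)$ that conjugate $N_0$ into itself act on $(\mathcal I^\bullet)^{N_0}$ by Hecke operators. Inverting $t_P$ gives a complex $\mathrm{Ord}$ of smooth $L(\mathbf Q_p)$-representations whose terms are injective for $L(\mathbf Z_p)$.

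Let $K_p\subset\mathrm{Iw}$ contain $N_0$ and have an Iwahori decomposition with Levi part $K_L$. Let $\mu$ be dominant, and work with a stable lattice in $V_\mu^\vee$ and its image in $(V_\mu^L)^\vee$. Both maps
$$(\mathcal I^\bullet\otimes V_\mu^\vee)^{K_p}\to(\mathcal I^\bullet\otimes V_\mu^\vee)^{K_LN_0}\to\big((\mathcal I^\bullet)^{N_0}\otimes(V^L_\mu)^\vee\big)^{K_L}$$
become isomorphisms after inverting $t_P$. For the first, a high power of $t_P$ makes any given vector $K_p$-invariant. For the second, the normalised action of $t_P$ is divisible by $p$ on the kernel of $V_\mu^\vee\to(V_\mu^L)^\vee$.

So $(\mathrm{Ord}\otimes(V_\mu^L)^\vee)^{K_L}$ computes ordinary cohomology. At Iwahori level this identification respects each $t_r$, because coset representatives can be chosen upper triangular.

Take $\mu=0$ and $K_L$ pro-$p$. Then $\mathrm{Ord}[\varpi]^{K_L}$ has finite total cohomology. Hence the minimal model of $\mathrm{Ord}$ over $L(\mathbf Z_p)$ is bounded with admissible terms.

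Choose a stable lattice $W^\circ\subset W$, and let $I'$ be the Iwahori subgroup of $L'$. Put
$$\Pi_?=\big(\mathrm{Ord}\otimes W^\circ\otimes C(\Gamma,\mathcal O)\big)^{Z_1\times I'},$$
where $(g,\gamma)$ acts on $C(\Gamma,\mathcal O)$ as translation by $\gamma\psi(g)^{-1}$. Then (1) holds. After twisting by $\gamma\mapsto\gamma^k$, the $\Gamma$-invariants of $C(\Gamma,\mathcal O)$ give the character $\psi^k$. So (2) and (3) follow from (3.2) on passing to rational Tate modules. ∎

# Part II. Local theory: augmented modules

## 4. Augmented modules

### 4.1. Making the action strict

**Definition 4.1.** An *augmented module* is a finitely generated projective $\Lambda[[\mathsf K]]$-module $M$ whose $\mathsf K$-action is extended to a continuous $\Lambda$-linear action of $\mathsf G$.

This is a $\Lambda$-adic form of the notion in [LTXZ24]. Put $g_b=\begin{pmatrix}p&b\\0&1\end{pmatrix}$. The operator $U$ acts on $\mathrm{Hom}_{\Lambda[[\mathsf I]]}(M,\mathcal S_{k,l})$ by
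$$(U\phi)(m)=\sum_{b=0}^{p-1}g_b\,\phi(g_b^{-1}m).$$

Let $\sigma=\begin{pmatrix}0&1\\p&0\end{pmatrix}$. It has order two in $\mathsf G$, and
$$\mathsf G=\mathsf K*_{\mathsf I}(\mathsf I\rtimes\langle\sigma\rangle).$$
So an augmentation of a projective $\Lambda[[\mathsf K]]$-module is the same as an involution that is $\sigma$-semilinear over $\Lambda[[\mathsf I]]$.

The indecomposable projective $\Lambda[[\mathsf I]]$-modules are $Q_\xi=\Lambda[[\mathsf I]]e_\xi$, where $\xi$ runs over the characters of the diagonal subgroup $\mu_{p-1}^2$. Let $\xi^s$ be $\xi$ with its two components exchanged. Call a projective module *balanced* if $Q_\xi$ and $Q_{\xi^s}$ occur equally often for every $\xi$. We need two observations.

- A balanced module admits a semilinear involution, since conjugation by $\sigma$ exchanges $Q_\xi$ and $Q_{\xi^s}$.
- A projective $\Lambda[[\mathsf K]]$-module $M$ is balanced. Indeed, $Q_\xi$ has multiplicity $\dim\mathrm{Hom}(M,\mathrm{Ind}_{\mathsf I}^{\mathsf K}\bar\xi)$, and the inductions of $\bar\xi$ and $\bar\xi^s$ have the same Jordan–Hölder factors.

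In particular, every finitely generated projective $\Lambda[[\mathsf K]]$-module can be augmented.

**Proposition 4.2.** *The three complexes $C_?$ can be made into complexes of augmented modules in such a way that $U$ acts on $H_?(K,\lambda_{k,l})^{\mathrm{ord}}$ as*
$$U_i\,U_{i-1}^{-1}\,(U_{i+1}U_{i-1}^{-1})^{-1/2},$$
*with the same branch of the square root in each case. In particular, $U$ commutes with the long exact sequence and has the same slopes as $U_i$.*

*Proof.* A homotopy equivalence of minimal complexes is an isomorphism. So $S$ is represented by an automorphism of each $C_?$.

After enlarging $E$, the action of $\mathcal O[S]$ extends to a finite product of rings $\mathcal O[[S-\zeta^2]]$ with $\zeta\in\mathcal O^\times$. As $p$ is odd, $S$ has a square root $S^{1/2}$ in this product, which we use for all three complexes. Null-homotopic maps form a closed set, so $S^{1/2}$ commutes with $\sigma$ up to homotopy.

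Over $\Lambda[[\mathsf I]]$, write $C_?=C'\oplus C''$ with $C'$ minimal and $C''$ contractible. The class $\sigma S^{-1/2}$ is represented by a semilinear automorphism $\theta$ of $C'$, and $\theta^2$ is homotopic to $1$. By minimality $\theta^2\equiv1$ modulo the radical, so $\theta^2$ generates a pro-$p$ group. Hence $\theta(\theta^2)^{-1/2}$ is a semilinear involution of $C'$ homotopic to $\theta$.

The terms of $C_?$ and $C'$ are balanced, so those of $C''$ are too. The complex $C''$ is a sum of shifts of complexes $Q\xrightarrow{1}Q$, one starting in each degree. By induction on the degree each $Q$ is balanced, so $C''$ also has a semilinear involution. Together the two involutions augment $C_?$.

Finally, $\mathrm{diag}(p,1)=s\sigma$ with $s=\begin{pmatrix}0&1\\1&0\end{pmatrix}$, so $U=[\mathsf Is\mathsf I]\circ[\sigma]$. The first factor depends only on the $\mathsf K$-action. On cohomology, the second depends only on the homotopy class of $\sigma$. Now apply Proposition 3.1(3). ∎

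### 4.2. Overconvergent coefficients

Let $\kappa(x)=\tau(x)^{k_0}[\langle x\rangle]$. An integral matrix $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ with $p\mid c$, $p\nmid d$ and $\det g\neq0$ acts on functions on $\mathbf Z_p$ by
$$(f|g)(z)=\kappa(cz+d)\,[\langle\det g\rangle]^{-1/2}\,f\!\left(\frac{az+b}{cz+d}\right).$$
Over an affinoid of $\mathscr B$, let $\mathcal D$ be the corresponding Banach module of distributions, for a sufficiently small radius of analyticity.

For an augmented module $M$, the module $\mathrm{Hom}_{\Lambda[[\mathsf I]]}(M,\mathcal D)$ is a summand of a finite sum of copies of $\mathcal D$, and $U$ is compact on it. Let
$$F_M(T,X)=\det(1-XU).$$
The usual arguments give the following.

- The coefficients of $F_M$ lie in $\Lambda$, as one sees in the Mahler basis [LWX17, §§2–3].
- At $w_k$ with $0\le k\equiv k_0 \pmod{p-1}$, the map $\mathcal D\to\mathcal S_{k,k}$ induces an isomorphism on the parts of slope less than $k+1$. This is because each $g_b$ is divisible by $p^{k+1}$ on its kernel.
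- Each irreducible component of the curve $F_M=0$ is the reduced curve cut out by an irreducible Fredholm factor [Con99, §4.2]. The reciprocal roots of this factor are integral, so its coefficients lie in $\Lambda$.

## 5. Ranks in algebraic representations

Let $\mathcal U=U(\mathfrak{sl}_{2,\mathcal O})$. For $c\in\mathbf Z_p$, let $\mathcal U_c$ be the quotient in which the Casimir element equals $c$. Write $\mathrm{Fil}_\bullet$ for the degree filtration, and use a hat for $p$-adic completion. There is a continuous homomorphism $\mathcal O[[\mathsf K_1]]\to\widehat{\mathcal U}$. We quote three facts from [Fu24, Thm. 1.5 and §3]; the first also follows from [AW14].

- **(F1)** The map $\mathcal O[[\mathsf K_1]]\to\widehat{\mathcal U}_c$ is injective for every $c\in\mathbf Z_p$.
- **(F2)** The ring $\mathcal U_c/\varpi$ is a domain, and $\mathrm{Fil}_j\,\mathcal U_c$ is a direct summand of rank $(j+1)^2$.
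- **(F3)** If $c$ is the Casimir eigenvalue on $\mathrm{Sym}^l$, then $\mathrm{Fil}_l\,\mathcal U_c$ maps isomorphically onto the image of $\widehat{\mathcal U}$ in $\mathrm{End}(\mathrm{Sym}^l)$.

**Lemma 5.1.** *Let $0\ne a\in\Lambda[[\mathsf K_1]]$. The kernel of $a$ on $\mathcal S_{k,l}$ has bounded dimension, uniformly for all $l\ge 0$ and all but finitely many $k$.*

*Proof.* We may divide $a$ by finitely many factors $T-T_0$, at the cost of discarding finitely many $k$. So assume that the specialisation $a(T_0)$ is non-zero for every $T_0\in p\mathbf Z_p$.

By (F1) and the compactness of $p\mathbf Z_p\times\mathbf Z_p$, there is an $m$ such that $a(T_0)\neq0$ in $\mathcal U_c/p^m$ for all $(T_0,c)$. The elements $a(T_0)$ take finitely many values in $\mathcal U/p^m$. These values lie in $\mathrm{Fil}_d$ for some $d$.

Let $l\ge d$, let $c$ be as in (F3), and let $x\in\mathrm{Fil}_{l-d}\,\mathcal U_c$ be indivisible by $\varpi$. By (F2), $x\,a(T_0)$ reduces to a non-zero element of $\mathrm{Fil}_l\,\mathcal U_c/p^m$. By (F3), it acts non-trivially on $\mathrm{Sym}^l$.

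So the left ideal generated by $a(T_0)$ in $\mathrm{End}(\mathrm{Sym}^l)$ has dimension at least $(l+1-d)^2$. This dimension is $l+1$ times the rank of $a(T_0)$. Hence the kernel has dimension at most $2d$. ∎

**Proposition 5.2.** *Let $C$ be a bounded complex of finite free $\Lambda[[\mathsf K_1]]$-modules. There is an integer $r$ such that*
$$\dim H^\bullet\big(\mathrm{Hom}_{\Lambda[[\mathsf K_1]]}(C,\mathcal S_{k,l})\big)=r(l+1)+O(1),$$
*uniformly for all $l\ge0$ and all but finitely many $k$.*

*Proof.* It suffices to prove such a formula for the rank of each differential. The ring $\Lambda[[\mathsf K_1]]$ is a Noetherian domain, so it satisfies the Ore conditions. A matrix over it can therefore be made diagonal by finitely many permutations, elementary operations, and multiplications of a row or column by a non-zero element.

By Lemma 5.1, each step changes the rank on $\mathcal S_{k,l}$ by $O(1)$. By the same lemma, each non-zero diagonal entry contributes $l+1+O(1)$. ∎

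## 6. Factors of finite degree

**Theorem 6.1.** *Let $M$ be an augmented module. If an irreducible Fredholm factor $F_1$ of $F_M$ is a polynomial in $X$, then its leading coefficient is a unit of $\Lambda$. Thus all its slopes are zero, at every point of $\mathscr B$.*

We show first that the leading coefficient is prime to $\varpi$, and then that it has no zero on $\mathscr B$.

### 6.1. The boundary of weight space

**Proposition 6.2.** *The leading coefficient of $F_1$ is not divisible by $\varpi$.*

*Proof.* We follow [LWX17, §3]. Adding an augmented module to $M$, we may assume that $M$ is free over $\Lambda[[\mathsf I]]$, of rank $m$ say. For the moment let the weight of $\mathcal D$ have its own variable $T'$. This gives a series $\sum c_nX^n$ over $\Lambda[[T']]$ which specialises to $F_M$ at $T'=T$.

**Step 1: a lower bound.** In a basis of $M$, the blocks of $U$ are limits of $\Lambda$-linear combinations of matrices in
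$$\begin{pmatrix}p\mathbf Z_p&\mathbf Z_p\\p\mathbf Z_p&\mathbf Z_p^\times\end{pmatrix}.$$
By [LWX17, Prop. 3.14], the $(j,j')$ entry of such a matrix in the Mahler basis lies in $(p,T')^{\max(j-\lfloor j'/p\rfloor,0)}$. Expanding principal minors gives $c_n\in(p,T')^{\nu(n)}$, where
$$\nu(0)=0,\qquad \nu(n+1)-\nu(n)=\lfloor n/m\rfloor-\lfloor n/pm\rfloor.$$
Let $b_n\in\Lambda$ be the coefficient of $T'^{\,\nu(n)}$ in $c_n$. For any valuation $v$ extending $v_p$, with $v(T)>0$ and $0<v(T')<1$, we get
$$v(c_n)\ge\nu(n)\,v(T'),\quad\text{with equality if and only if } b_n\in\Lambda^\times. \tag{6.1}$$

**Step 2: the bound is attained.** Let $k\ge1$ and $n_k=kpm$. Then $\nu(n_k)=k(p-1)n_k/2$. The line $\ell_k$ of slope $k(p-1)$ through $(n_k,\nu(n_k))$ supports the graph of $\nu$.

Put $T=0$, and specialise $T'$ to a weight $x^{k-1}\epsilon$ with $\epsilon$ of conductor $p^2$. Then $v_p(T')=1/(p-1)$. The functions that are polynomial of degree less than $k$ on each coset of $p\mathbf Z_p$ give a classical quotient of dimension $n_k$.

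The Atkin–Lehner operator pairs its $U$-eigenvalues with those of the analogous space for $\epsilon^{-1}$, twisted by a character of $\det$. Paired eigenvalues have product of valuation $k$. This is [LWX17, Prop. 3.22], which is a computation with smooth principal series of $\mathrm{GL}_2(\mathbf Q_p)$.

So the slopes of the two spaces add up to $kn_k$. By Step 1, which applies to every $k_0$ and every such twist, each space contributes at least $kn_k/2$. Each therefore contributes exactly this amount. By (6.1), there is an $n$ with $(n,\nu(n))\in\ell_k$ and $b_n\in\Lambda^\times$.

**Step 3: conclusion.** Put $T'=T$. For $0<u<1$, form Newton polygons using the Gauss valuation with $v(T)=u$, and divide all slopes by $u$. The rescaled slopes vary continuously with $u$. By (6.1) and Step 2, the number of rescaled slopes of $F_M$ less than $k(p-1)$ is independent of $u$, and so is the number equal to $k(p-1)$.

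Let $s(u)$ be the largest rescaled slope of $F_1$. The set on which $s(u)=k(p-1)$ is then both open and closed in $(0,1)$. If $\varpi$ divided the leading coefficient of $F_1$, we would have $s(u)\to\infty$ as $u\to0$. For large $k$ this set would be non-empty and proper, which is impossible. ∎

### 6.2. Excluding poles

Let $\Gamma_{\mathrm{cyc}}=\mathrm{Gal}(\mathbf Q_p(\mu_{p^\infty})/\mathbf Q_p)$. Let $\mathscr X$ be a smooth connected rigid curve, and $V$ a rank two family of representations of $G_{\mathbf Q_p}$ on it. Let $h,\beta\in\mathcal O(\mathscr X)$, with $h$ non-constant and $\beta\ne0$. Suppose that the Sen operator has eigenvalues $0$ and $-h$.

Suppose also that $V$ is *weakly refined by $\beta$* on $\{\beta\ne0\}$. This means that there is a Zariski-dense set of points at which $h$ is a positive integer and $V$ is crystalline with Frobenius eigenvalue $\beta$, and that for every $C$ the points of this set with $h>C$ accumulate at each of its points.

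Liu's theorem [Liu15], in the form of [DL16, §4], then says the following.

**(L)** For an affinoid $\mathrm{Sp}\,A\subset\{\beta\neq0\}$ and an integer $j>\sup_{\mathrm{Sp}\,A} v_p(\beta)$, localisation gives an isomorphism of line bundles
$$\mathbf D^\dagger_{\mathrm{rig}}(V_A)^{\varphi=\beta,\ \Gamma_{\mathrm{cyc}}=1}\ \cong\ \big(\mathbf D^+_{\mathrm{dif}}(V_A)/t^j\big)^{\Gamma_{\mathrm{cyc}}}.$$

The next result is the local content of the Diao–Liu theorem. We give a quantitative version of their argument that uses only (L).

**Proposition 6.3.** *The function $\beta$ has no zero on $\mathscr X$.*

*Proof.* Suppose that it has one. Choose a closed disc $\mathrm{Sp}\,A$ around it, with $A=E\langle y\rangle$, on which $\beta$ is $y^r$ times a unit, where $r\ge1$.

By [BC08], after shrinking the disc, $\mathbf D=\mathbf D^\dagger_{\mathrm{rig}}(V_A)$ has a basis in which the matrix of $\varphi$ and its inverse are bounded, say by $p^C$. Fix an integer $R\ge 2C+1$ and put $\rho=p^{-R}$. Let $\mathrm{Sp}\,A'$ be the annulus $\rho\le|y|\le1$. All logarithms below are to base $p$.

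**Step 1: truncated periods.** For $j\geq 1$ put $\mathcal L_j=(\mathbf D^+_{\mathrm{dif}}(V_A)/t^j)^{\Gamma_{\mathrm{cyc}}}$. This is a finite torsion-free $A$-module whose formation commutes with flat base change. By (L) it is free of rank one.

The Sen operator on $t^j\mathbf D_{\mathrm{Sen}}$ has determinant $j(j-h)$. So $\mathcal L_{j+1}\to\mathcal L_j$ is injective, and its cokernel is killed by $h-j$. In particular the length of the cokernel is bounded independently of $j$.

By (L), the cokernel can be non-zero at a point $y\neq0$ only if $h(y)=j\le v_p(\beta(y))$. So whenever it is non-zero,
$$v_p(j-h(0))\ge j/r-C'$$
for a constant $C'$. Two such integers $j<j'$ satisfy $j'-j\ge p^{\,j/r-C'}$. Hence there are only $o(\log k)$ of them below $k$.

Fix $j_0>\sup_{\mathrm{Sp}\,A'}v_p(\beta)$. Let $e\in\mathbf D_{A'}^{\varphi=\beta}$ correspond under (L) to a generator of $\mathcal L_{j_0}$. For $k\geq j_0$ we have $\mathcal L_k=P_k\mathcal L_{j_0}$, where $P_k\in\mathcal O[y]$ is monic of degree $d_k=o(\log k)$.

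Expand the coordinates of $P_ke$ in powers of $y$. Write $P_ke=e^++e^-$, where $e^-$ collects the negative powers. Let $Z$ be the variable of the Robba ring, and let $q$ be the minimal polynomial of $\zeta_{p^n}-1$ for a fixed large $n$. Modulo $q^k$, the element $P_ke$ comes from $\mathbf D/q^k$. Therefore
$$q^k\ \text{ divides }\ e^-.$$

**Step 2: growth of $e$.** Let $|\cdot|_{u,\varrho}$ be the maximum of the Gauss norms of the coordinates at $v_p(Z)=u/\deg q$ and $|y|=\varrho$. We take $n$ so large that everything converges for $0<u\le p$.

The equation $\varphi(e)=\beta e$ gives
$$\Big|\log|e|_{u/p,\varrho}-\log|e|_{u,\varrho}+\log|\beta|_\varrho\Big|\le C.$$
Since $\log|\beta|_1-\log|\beta|_\rho=rR$, for $a\ge1$ we obtain
$$\log|e|_{p^{-a},\rho}=O(a),\qquad \log|e|_{p^{-a},\rho}-\log|e|_{p^{-a},1}\ge a-O(1). \tag{6.2}$$

**Step 3: the polar part is negligible.** We have $\log|q|_u=-\min(1,u)$ and $|e^-|_{u,\rho}\le|e|_{u,\rho}$. The function $f(u)=\log|e^-/q^k|_{u,\rho}$ is convex. With $u_1=p^{-a-1}$, it satisfies
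$$f(p)\le k+O(1),\qquad f(u_1)\le ku_1+O(a).$$
By convexity $f(pu_1)\le2ku_1+O(a)$, so
$$\log|e^-|_{p^{-a},\rho}\le-(p-2)ku_1+O(a).$$

Take $a=\lfloor\frac12\log k\rfloor$. The right side is then at most $-\sqrt k/p+O(\log k)$. On the other hand, $|P_k|_\rho\ge\rho^{d_k}$, so $\log|P_ke|_{p^{-a},\rho}\ge-O(\log k)$ by (6.2).

Hence for large $k$,
$$\rho^{d_k}|e|_{p^{-a},\rho}\le|P_ke|_{p^{-a},\rho}=|e^+|_{p^{-a},\rho}\le|e^+|_{p^{-a},1}\le|e|_{p^{-a},1}.$$
With (6.2) this gives $a\le Rd_k+O(1)$. That contradicts $d_k=o(\log k)$. ∎

### 6.3. Proof of Theorem 6.1

Let $c\in\Lambda$ be the leading coefficient of $F_1$, and suppose that it is not a unit. By Proposition 6.2 and Weierstrass preparation, $c$ has a zero on $\mathscr B$. We build a family of Galois representations that contradicts Proposition 6.3.

**Step 1: a Galois pseudocharacter.** Decomposing $M$, we may assume that it has a central character. Its Pontryagin dual is then a locally admissible representation of $\mathrm{GL}_2(\mathbf Q_p)$ lying in finitely many blocks.

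By [Paš13, Thm. 1.5], the centre of each block is the deformation ring, with fixed determinant, of a two-dimensional pseudocharacter of $G_{\mathbf Q_p}$. The centre acts on the Banach representation attached to an irreducible Galois representation through the trace of that representation. So the product $\mathcal R$ of these rings acts on $M$, commuting with $\Lambda$ and $\mathsf G$.

Apply the eigenvariety construction of [Buz07] to $\mathcal R[U]$ acting on $\mathrm{Hom}_{\Lambda[[\mathsf I]]}(M,\mathcal D)$. Let $\mathscr Y$ be a reduced irreducible component lying over the curve $F_1=0$, and let $\beta$ be the eigenvalue of $U$ on it.

**Step 2: filling in the punctures.** The curve $\mathscr Y$ is finite over $\{c\neq0\}\subset\mathscr B$. If a function on $\mathscr Y$ is bounded by $1$, so are the coefficients of its characteristic polynomial. They extend over the zeros of $c$ and hence lie in $\Lambda$. So the functions bounded by $1$ form a domain finite over $\Lambda$. It contains $\beta$ and the image of $\mathcal R$.

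Let $\mathbb I$ be its normalisation in a finite extension of its fraction field over which the pseudocharacter is a trace. The generic fibre $\mathscr X$ of $\mathrm{Spf}\,\mathbb I$ is a smooth connected curve, finite over $\mathscr B$. Over $\{c\neq 0\}$, its points give the same eigensystems as the points of $\mathscr Y$.

The norm of $\beta$ is a power of $c$, up to sign. So $\beta$ has a zero on $\mathscr X$. It also lies in the maximal ideal of $\mathbb I$, so $v_p(\beta)>0$ everywhere.

**Step 3: crystalline points.** Take a point above $w_k$ with $k\equiv k_0 \pmod{p-1}$, $c(w_k)\ne0$ and $v_p(\beta)<k/2$. By §4.2, its eigensystem occurs in $\mathrm{Hom}_{\Lambda[[\mathsf I]]}(M,\mathcal S_{k,k})$.

An eigenvector gives a map from a locally algebraic representation into the Banach dual of the specialisation of $M$ at $w_k$. The smooth part is the unramified principal series with parameters $\beta$ and $p^{k+1}/\beta$, which is irreducible because $v_p(\beta)<k/2$. By Berger–Breuil [BB10], the universal unitary completion is irreducible. Up to twist, it is attached to the irreducible crystalline representation with these Frobenius eigenvalues and with Sen weights $0$ and $-(k+1)$.

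The twist is the specialisation of one $\Lambda$-valued character, which we remove. The pseudocharacter is generically irreducible, so it is the trace on an $\mathbb I$-lattice. This lattice gives a rank two family $V$ on $\mathscr X$.

The points just considered are Zariski-dense and have the accumulation property of §6.2. So $V$ is weakly refined by $\beta$, with $h=1+\log(1+T)/p$ (here $\log$ is the $p$-adic logarithm). Proposition 6.3 shows that $\beta$ has no zero, which contradicts Step 2. ∎

# Part III. $p$-adic families

## 7. Proof of Theorem A

It suffices to treat the integers $k\equiv k_0 \pmod{p-1}$, for each of the finitely many classes $k_0$.

### 7.1. Boundedness

Apply Proposition 5.2 to the three complexes $C_?$, and combine the results using Proposition 3.1(2) and (2.1). We obtain $r\in\frac12\mathbf Z$ such that
$$\dim H_!(K_{\mathsf K_1},\lambda_{k,l})^{\mathrm{ord}}=r(l+1)+O(1)$$
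for all relevant $(k,l)$ with $k$ large.

Take $l=k-2(p-1)$. The left side vanishes by (3.1), so $r=0$. Now take $l=k$. This bounds the dimension at level $K_{\mathsf K_1}$, and hence at level $K$. This proves (1).

### 7.2. Absence of bounded positive slopes

Augment the complexes $C_?$ as in Proposition 4.2. Let $M$ be the direct sum of all their terms, and let $\mathscr Z\subset\mathscr B\times\mathbf G_m$ be the reduced curve $F_M=0$.

By Riesz theory, each complex $\mathrm{Hom}_{\Lambda[[\mathsf I]]}(C_?,\mathcal D)$ defines a bounded complex of coherent sheaves supported on $\mathscr Z$, with terms flat over $\mathscr B$. There is a subset $\Sigma\subset\mathscr Z$, finite in every affinoid, outside which $\mathscr Z$ is étale over $\mathscr B$ and all the cohomology sheaves are flat over $\mathscr B$.

Outside $\Sigma$, cohomology commutes with specialising the weight. The total dimension of the generalised eigenspace at a point therefore depends only on the irreducible component $\mathscr Z_1$ containing the point. Call this dimension $m_?(\mathscr Z_1)$, and put
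$$m_!=\tfrac12(m_c+m_\varnothing-m_\partial).$$
By §4.2 and (2.1), we have the following.

> **(7.1)** If $(w_k,\beta^{-1})\in\mathscr Z_1\setminus\Sigma$ and $v_p(\beta)<k+1$, then the generalised $\beta$-eigenspace of $U$ on $H_!(K,\lambda+k\eta)^{\mathrm{ord}}$ has dimension $m_!(\mathscr Z_1)$.

Suppose that (2) fails for some $h$. Since $U$ and $U_i$ have the same slopes, there are infinitely many $k$ for which $U$ has an eigenvalue $\beta$ on $H_!(K,\lambda+k\eta)^{\mathrm{ord}}$ with $0<v_p(\beta)\le h$. The corresponding points $(w_k,\beta^{-1})$ lie in a single affinoid. So one of them has $k\ge h$ and is not in $\Sigma$.

Let $\mathscr Z_1$ be its component, cut out by an irreducible factor $F_1=\sum c_nX^n$. By (7.1), $m_!(\mathscr Z_1)\geq 1$. As $F_1$ has a positive slope, Theorem 6.1 shows that it is not a polynomial.

Choose $n$ larger than the bound in (1), with $c_n\neq0$. There is an $h'$ such that $v_p(c_n(w_k))\le h'$ for infinitely many $k\equiv k_0$. For these $k$, the series $F_1(w_k,X)$ has at least $n$ reciprocal roots of valuation at most $h'$, because all its slopes are non-negative.

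For all but finitely many of these $k$, we have $k\ge h'$ and the corresponding points avoid $\Sigma$. In particular the roots are distinct. By (7.1),
$$\dim H_!(K,\lambda+k\eta)^{\mathrm{ord}}\ge n,$$
which contradicts (1). This proves (2). ∎

## 8. Classical families

A point of $\mathscr E$ of dominant integral weight $\mu$ has *non-critical slope* if $v_p(\alpha_r)<\mu_r-\mu_{r+1}+1$ for $1\le r\le N-1$. At such a point overconvergent and classical cohomology agree, with and without compact supports [BW21, Thm. 4.4, Rem. 4.6].

**Lemma 8.1.** *Let $y\in\mathscr E$ come from a strongly non-critical refined RACAR. Every point near $y$ of dominant integral weight and non-critical slope occurs in classical interior cohomology.*

*Proof.* Compare [BW21, Prop. 5.15]. The eigensystem of $y$ does not occur in classical boundary cohomology. By strong non-criticality and the five lemma, it does not occur in overconvergent boundary cohomology. By Nakayama's lemma, applied to a bounded slope part, neither does the eigensystem of any nearby point.

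At a nearby point of dominant integral weight and non-critical slope, the eigensystem therefore occurs in classical cohomology but not in classical boundary cohomology. So it occurs in interior cohomology. ∎

*Proof of Theorem B.* (1) Let $\mathscr C$ be a full classical family through $x$. Shrink it so that all slopes are constant on it and the weight map is finite onto an affinoid of $\mathscr W_0$. This map is open, because $\mathscr C$ has pure dimension $\dim\mathscr W_0$.

The weights with some gap below a given bound lie on finitely many hypersurfaces of $\mathscr W_0$. So $\mathscr C$ contains a refined RACAR $y$ of non-critical slope. Let $\lambda$ be its weight.

The pure weights $\lambda+(p-1)p^m\eta$ tend to $\lambda$ as $m\to\infty$. They lift to points $y_m\in\mathscr C$ tending to $y$. These points have non-critical slope and satisfy $(\dagger_i)$, with $v_p(\alpha_i)$ constant. By Lemma 8.1 they occur in interior cohomology for large $m$. This contradicts Theorem A(2).

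(2) The overconvergent cohomology at $x$ lies in the cuspidal range, which has length $\lfloor(N-1)/2\rfloor$. By Newton's bound [Han17, Prop. B.1], every irreducible component through $x$ has dimension at least
$$N-\lfloor(N-1)/2\rfloor=\dim\mathscr W_0.$$
If cuspidal classical points were dense in such a component, it would lie over $\mathscr W_0$ and have exactly this dimension. Its map to $\mathscr W_0$ would then be open.

Choose a point of the component whose weight is pure and dominant with large gaps, and which lies in the neighbourhood of $x$ given by Lemma 8.1. The last paragraph of the proof of (1), applied to this point, again contradicts Theorem A(2). ∎

*Proof of Corollary C.* Let $\lambda$ be the weight of $\pi$, and put $h_j=j-\lambda_j$. This sequence is strictly increasing. The slopes of $\tilde\pi_w$ are
$$v_p(\alpha_r)=\sum_{j\le r}\big(h_{w(j)}-h_j\big).$$
So $v_p(\alpha_r)=0$ exactly when $w$ preserves $\{1,\dots,r\}$. The hypotheses on $w$ therefore give $(\dagger_i)$, and Theorem B(1) applies. ∎
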